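\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jX}{\langle X\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The threshold for uniqueness in SQG and Euler]{Osgood's condition is the threshold for uniqueness in the SQG and Euler equations}
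\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35Q35, 35Q31, 35A02}
\keywords{Surface quasi-geostrophic equation, Euler equations, nonuniqueness, Osgood condition}

\begin{abstract}
We show that a bound $\norm{\nabla\theta}_{L^p}\le\Gamma(p)$ on a solution of the unforced, inviscid surface quasi-geostrophic equation forces its uniqueness among weak solutions if and only if $\int^\infty dp/\Gamma(p)=\infty$. The same dichotomy holds for the two-dimensional Euler equations with $\nabla u$ in place of $\nabla\theta$. Thus Yudovich's 1995 criterion, in its velocity-gradient form, is sharp. The counterexamples also give nonuniqueness for the three-dimensional Euler equations in uniformly local spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
We consider the surface quasi-geostrophic equation
\[
(SQG)\qquad \partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\theta,
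\]
and the Euler equations in vorticity form
\[
(E)\qquad \partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega,
\]
both on $\R^2$ and without forcing.

Ambrose, Cozzi, Erickson, and Kelliher \cite{ACEK} proved that $(SQG)$ has a unique short-time solution in $C^r$, $r>1$, even when the data do not decay. They also treated $(SQG)$ and the three-dimensional Euler equations in uniformly local Sobolev spaces. In all of these classes the velocity is Lipschitz. The question addressed here is where, below Lipschitz regularity, uniqueness ends.

Yudovich \cite{Y95} found a sufficient condition. If $\norm{\nabla u}_{L^p}\le\Gamma(p)$ for all large $p$, then his energy argument for $(E)$ gives uniqueness provided that
\begin{equation}\label{osgood}
\int_2^\infty\frac{dp}{\Gamma(p)}=\infty .
\end{equation}
This is Osgood's condition for the modulus of continuity $r\,\Gamma(\log(1/r))$ of $u$. The same argument applies to $(SQG)$, with $\nabla\theta$ in place of $\nabla u$. For ordinary differential equations, Osgood's condition cannot be weakened. We prove that it cannot be weakened for $(SQG)$ or $(E)$ either.

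Our datum is a steady state built from concentric unstable annuli, the $n$th having radius $\ell_n$ and growth rate proportional to $b^n$. A disturbance of one annulus grows and excites the next larger one. The transfer to annulus $n$ takes time $O(b^{-n}\log(1/\ell_{n+1}))$, and these times can be made summable whenever \eqref{osgood} fails.

The obstacle is that the motion of an annulus is unknown once its instability saturates. For $(SQG)$ we do not even know that it stays smooth. This unknown motion could cancel the excitation of the next annulus. We rule out cancellation by \emph{resonance}. We take $b=1+\beta$ with $\beta$ small, and use an annulus that induces no rotation at its center. Neighboring annuli then have nearly the same unstable eigenvalue, so the excitation delivered \emph{before} saturation is amplified by a factor $1/\beta$. It outweighs anything that can happen afterwards. About the saturated annuli we use only conservation of $L^p$ norms and a moment bound.

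\subsection{Main results}
Throughout, $\Gamma:[2,\infty)\to[1,\infty)$ is nondecreasing. Admissible solutions are weak solutions whose $L^p$ norms do not exceed their initial values; see Definition \ref{D:adm}. The two theorems below are proved together, as Theorems \ref{T:uniq} and \ref{T:nonuniq}.

\begin{theorem}\label{T:SQG}
(i) Assume \eqref{osgood}. An admissible solution of $(SQG)$ on $[0,T]$ with $\norm{\nabla\theta(t)}_{L^p}\le\Gamma(p)$ for all $p\ge2$ and $t\in[0,T]$ is the only admissible solution with its initial datum.

(ii) Assume that \eqref{osgood} fails. There is a radial, compactly supported $\theta^0$, smooth away from the origin, with
\[
\norm{\nabla\theta^0}_{L^p}+\norm{\nabla u^0}_{L^p}\le\Gamma(p)\quad\text{for all }p\ge2,
\]
which is the initial datum both of a steady solution and of a continuum of other global admissible solutions. None of these agrees with the steady solution on any interval $[0,T]$.
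\end{theorem}

\begin{theorem}\label{T:Euler}
Theorem \ref{T:SQG} holds for $(E)$, with $\norm{\nabla u(t)}_{L^p}\le\Gamma(p)$ as the hypothesis in (i). In (ii), the datum is a nonnegative, radial, compactly supported vorticity, smooth away from the origin, with $\norm{\nabla u^0}_{L^p}\le\Gamma(p)$ for all $p\ge2$.
\end{theorem}

Parts (i) are Yudovich's argument; parts (ii) are the new results. For example, the bound $p\log p$ gives uniqueness, while $p(\log p)^{1+\epsilon}$ does not, for any $\epsilon>0$. Corollary \ref{C:3D} transfers (ii) to bounded, non-decaying solutions of the three-dimensional Euler equations.

\begin{remark}
Let $\mathfrak m$ be any concave modulus of continuity with $\int_0^1dr/\mathfrak m(r)<\infty$. Take $\Gamma(p)$ proportional to $e^p\mathfrak m(e^{-p})$, and apply Morrey's inequality with $p=\log(1/|x-y|)$. Then $u^0$ in (ii), and for $(SQG)$ also $\theta^0$, has modulus of continuity $C\mathfrak m$. In particular, the data can be taken in $C^r$ for every $r<1$.
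\end{remark}

\begin{remark}
The theorems concern weak--strong uniqueness: we do not claim that the unsteady solutions in (ii) retain the gradient bound. For $(E)$ they do retain the bound $\norm{\omega(t)}_{L^p}\lesssim\Gamma(p)$. Yudovich's condition on the vorticity alone, $\int^\infty dp/(p\norm{\omega}_{L^p})=\infty$, contains an extra factor $p$ from the Calder\'on--Zygmund inequality. Whether that factor is needed is not decided here.
\end{remark}

\subsection{Prior work}
Uniqueness for $(E)$ with bounded vorticity is due to Yudovich \cite{Y63}. For $(SQG)$, see Wu \cite{Wu} and \cite{ACEK} for H\"older solutions, and Azzam and Bedrossian \cite{AB} for uniqueness under BMO-type bounds. Resnick \cite{Res} constructed global weak solutions in $L^2$, and we use his compactness argument. Buckmaster, Shkoller, and Vicol \cite{BSV} proved nonuniqueness for $(SQG)$ in spaces of negative regularity.

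With a force, Vishik \cite{Vis} obtained nonuniqueness for $(E)$ with vorticity in $L^p$ from an unstable radial vortex. Castro, Faraco, Mengual, and Solera \cite{CFMS} did the same for $(SQG)$ in supercritical Sobolev spaces. They obtain unstable vortices by smoothing a profile with two jumps, as we do. The instability of an annular vortex patch goes back to Michalke and Timme \cite{MT}.

Nonuniqueness for the unforced equation $(E)$ with $L^p$ vorticity was addressed in 2026 by Coiculescu \cite{Coi}, by Hou, Qin, Song, and Zhang \cite{HQSZ}, by Choi \cite{Choi}, and in a preprint of Pappalettera and Sorella cited in \cite{Choi}. The idea of passing a disturbance outward through infinitely many scales, and then taking a limit of finite cascades, appears in these works. The closest to ours is \cite{Coi}, where each unstable ring saturates and then excites the next ring, and where part of the verification is computer-assisted. Choi uses quadrupoles of small patches and reaches $\norm{\omega^0}_{L^p}\asymp p^{4+\epsilon}$, noting that this does not reach Yudovich's condition. Theorem \ref{T:Euler} lowers this growth to $p(\log p)^{1+\epsilon}$. The resonant transfer used here needs no description of the saturated motion and no computer assistance, which is also why it applies to $(SQG)$.

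\subsection{Organization of the paper}
Section \ref{S:prelim} contains definitions and the properties of a single annulus. Section \ref{S:uniq} proves uniqueness. In Section \ref{S:cascade} we analyze finite cascades, and in Section \ref{S:nonuniq} we pass to the limit. The annulus is constructed in Appendix \ref{A:annulus}.

\section{Definitions and preliminary lemmas}\label{S:prelim}

We treat both equations at once. Let $\sigma=1$ for $(SQG)$ and $\sigma=0$ for $(E)$, and set
\[
\cG=(-\Delta)^{-1+\sigma/2},\qquad V[\theta]=\nabla^\perp\cG\theta,\qquad\nabla^\perp=(-\partial_2,\partial_1).
\]
Thus $\cG$ is convolution with $\Phi=1/(2\pi|x|)$ if $\sigma=1$, and with $\Phi=-(2\pi)^{-1}\log|x|$ if $\sigma=0$. With $\theta=-\omega$ when $\sigma=0$, both equations read
\begin{equation}\label{eq}
\partial_t\theta+V[\theta]\cdot\nabla\theta=0 .
\end{equation}
Radial functions are steady solutions.

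We write $(r,\varphi)$ for polar coordinates, $z=re^{i\varphi}$, and $V_r$ for the radial component of $V$. We set $\jX=(1+|X|^2)^{1/2}$, $\norm{\cdot}_p=\norm{\cdot}_{L^p}$, and $(F,\chi)=\int F\chi$, with no complex conjugation. A function is \emph{symmetric} if it is invariant under rotation by $2\pi/3$. A \emph{mollifier} $J$ of radius $\varepsilon$ is convolution with $\varepsilon^{-2}j(\cdot/\varepsilon)$, where $j\ge0$ is a fixed smooth radial function of mass one supported in the unit disc.

\subsection{Admissible solutions}
\begin{definition}\label{D:adm}
Let $\theta^0$ have compact support and lie in $L^\infty$ if $\sigma=1$, or in $L^4$ if $\sigma=0$. An \emph{admissible solution} on $[0,T]$ is a weakly continuous map $\theta:[0,T]\to L^2$ with $\theta(0)=\theta^0$ that solves \eqref{eq} in distributions and satisfies $\norm{\theta(t)}_p\le\norm{\theta^0}_p$ for $1\le p\le\infty$. If $\sigma=0$ we also require the supports of $\theta(t)$ to stay in a bounded set.
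\end{definition}

\subsection{Estimates on the velocity}
We use the norms
\[
\begin{array}{lll}
\norm{v}_*=\norm{v}_9,& [g]=\norm{g}_1+\norm{g}_\infty&\text{if }\sigma=1,\\[2pt]
\norm{v}_*=\norm{v}_\infty,& [g]=\norm{g}_1+\norm{g}_4&\text{if }\sigma=0 .
\end{array}
\]

\begin{lemma}\label{L:vel}
Let $g$ be symmetric.
\begin{enumerate}
\item[(a)] $\norm{\jX^{-2}V[g]}_2\lesssim\norm{g}_2$.
\item[(b)] If $[g]\lesssim1$, then $\norm{V[g]}_*\lesssim\min\{1,\norm{\jX^2g}_2^{2/9}\}$.
\item[(c)] Fix $r_0>0$. If $\supp g\subset\{|X|\le r_0/2\}$, then $|V_r[g](X)|\lesssim|X|^{-4}\int|X'|^3|g|\,dX'$ for $|X|\ge r_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\sigma=1$, (a) and (b) follow from the boundedness of the Riesz transforms and interpolation. For $\sigma=0$, symmetry gives $V[g]$ mean zero on circles about the origin. Hence $\norm{V[g]/r}_2\le\norm{\nabla V[g]}_2=\norm{g}_2$, which is (a). Part (b) follows from $\norm{V[g]}_\infty\lesssim\norm{g}_1+\norm{g}_3$, together with $\norm g_1\lesssim\norm{\jX^2g}_2$ and $\norm g_3\le\norm g_2^{1/3}\norm g_4^{2/3}$.

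For (c), expand $\Phi(X-X')$ in $X'$ to second order. By symmetry, the Taylor polynomial contributes only multiples of $\Phi$ and $\Delta\Phi$ to $\cG g$. These are radial and do not affect $V_r$. The gradient of the remainder is $O(|X'|^3|X|^{-4})$.
\end{proof}

\begin{lemma}\label{L:comm}
Let $\psi\in C_c^\infty$, and let $J$ have radius $\varepsilon\ge0$, with $J=I$ if $\varepsilon=0$. For real symmetric $F\in L^2$,
\[
\int F\,V[JF]\cdot\nabla\psi=(\cK_\varepsilon F,F),
\]
where the operator $\cK_0$ is compact into $L^2$ and $\norm{\cK_\varepsilon-\cK_0}\le C_\psi\varepsilon$.
\end{lemma}
\begin{proof}
If $\sigma=0$, take $\cK_\varepsilon F=V[JF]\cdot\nabla\psi$. Use Lemma \ref{L:vel}(a), the identity $\norm{\nabla V[F]}_2=\norm F_2$, and Rellich's theorem.

If $\sigma=1$, the components of $VJ$ are skew-adjoint, so we may take $\cK_\varepsilon=\frac12\sum_i[\partial_i\psi,V_iJ]$. Up to a constant, its kernel in Fourier variables is $\widehat{\nabla\psi}(\xi-\xi')\cdot(m_\varepsilon(\xi')-m_\varepsilon(\xi))$, where $m_\varepsilon$ is the symbol of $VJ$. We have $|m_0(\xi)-m_0(\xi')|\le2|\xi-\xi'|/|\xi|$. So the part $|\xi|\le\Lambda$ of $\cK_0$ is Hilbert--Schmidt, and the rest has norm $O(1/\Lambda)$ by Schur's test. Finally, $m_\varepsilon-m_0$ has Lipschitz constant $O(\varepsilon)$, and Schur's test applies again.
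\end{proof}

\subsection{An unstable annulus}
Let $\Theta\in C_c^\infty$ be radial, and write $V[\Theta]=\Omega(r)X^\perp$. Then $\Omega$ is smooth, has bounded gradient, and satisfies $|\Omega|\lesssim\jX^{-2}$. For a test function $\chi$, put
\[
\Xi_\chi=-\cG(r^{-1}\Theta'\partial_\varphi\chi),\qquad L\chi=\Omega\,\partial_\varphi\chi+\Xi_\chi .
\]
An integration by parts gives
\begin{equation}\label{dual}
-\int(V[g]\cdot\nabla\Theta)\,\chi=(g,\Xi_\chi),
\end{equation}
so $L$ is the transpose of the linearization of \eqref{eq} at $\Theta$. We measure test functions by
\[
\norm{\chi}_\cX=\sup\,\jX^2(|\chi|+|\partial_\varphi\chi|+|\nabla\chi|).
\]
Let $\cD$ be the space of symmetric $C_c^\infty$ functions with finitely many angular Fourier modes. Fix a smooth radial cutoff $0\le\zeta\le1$ that equals $1$ for $r\le2$ and $0$ for $r\ge3$.

\begin{prop}\label{P:annulus}
There are a radial $\Theta\in C_c^\infty$, numbers $r_0>0$, $\lambda\in\mathbb C$, and $0<\gamma_0<\kappa:=\re\lambda$, and a smooth function $\chi_*=g_*(r)e^{3i\varphi}$ with $\norm{\chi_*}_\cX<\infty$ and $L\chi_*=\lambda\chi_*$, such that the following hold.
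\begin{enumerate}
\item[(a)] $\supp\nabla\Theta\subset\{r_0<r<2\}$ and $\Omega(0)=0$. If $\sigma=0$, then $\Theta\le0$.
\item[(b)] Each $\chi\in\cD$ can be written as $\chi=\mu_\chi\chi_*+\mu'_\chi\overline{\chi_*}+\chi^\flat$, where $\norm{e^{\tau L}\chi^\flat}_\cX\le C_\chi e^{\gamma_0\tau}$ for $\tau\ge0$.
\item[(c)] For $\chi=\zeta z^3$, we have $\mu'_\chi=0$ and $\mu:=\mu_\chi\ne0$.
\item[(d)] The function $\Xi:=\Xi_{\chi_*}$ lies in $L^2\cap L^\infty$, and $|\Xi-\nu z^3|\lesssim r^{13/4}$ for some $\nu\ne0$.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{A:annulus}. Part (c) says that the unstable mode carries a third moment. Part (d) says that a third moment placed near the center excites the unstable mode. We fix these objects, and set $\gamma=(\gamma_0+\kappa)/2$.

\section{Uniqueness under Osgood's condition}\label{S:uniq}

\begin{theorem}\label{T:uniq}
Assume \eqref{osgood}. Let $\theta$ and $\bar\theta$ be admissible solutions on $[0,T]$ with the same datum, and let $\bar u=V[\bar\theta]$. Suppose that, for all $p\ge2$ and all $t$, we have $\norm{\nabla\bar\theta(t)}_p\le\Gamma(p)$ if $\sigma=1$, and $\norm{\nabla\bar u(t)}_p\le\Gamma(p)$ if $\sigma=0$. Then $\theta=\bar\theta$.
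\end{theorem}
\begin{proof}
We follow \cite{Y95}. Let $f=\theta-\bar\theta$, $w=V[f]$, and $\mathcal E=\norm{w}_2^2$.

If $\sigma=1$, then $\mathcal E=\norm f_2^2$. Since $\bar\theta\in L^\infty H^1$ and $\partial_t\bar\theta\in L^\infty L^2$, we may use $\bar\theta$ as a test function. With $\norm{\theta(t)}_2\le\norm{\theta^0}_2$, this gives $\mathcal E(t)\le2\int_0^t\!\int|f||w||\nabla\bar\theta|$.

If $\sigma=0$, then $f$ has compact support and mean zero, so $w\in L^\infty(H^1\cap L^\infty)$. The energy identity for $w$ gives $\mathcal E(t)\le2\int_0^t\!\int|w|^2|\nabla\bar u|$.

In both cases, H\"older's inequality and interpolation with $L^\infty$ bound the inner integral by $C\Gamma(p)\mathcal E^{1-1/p}$. The constant is independent of $p\ge2$, because the Riesz transforms are used only on $L^{2p'}$ with $2\le2p'\le4$. For small $\mathcal E$, the choice $p=\log(1/\mathcal E)$ gives the bound $C\mathcal E\,\Gamma(\log(1/\mathcal E))$. By \eqref{osgood} and Osgood's lemma, $\mathcal E=0$.
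\end{proof}

\section{A cascade of concentric annuli}\label{S:cascade}

Let $b=1+\beta\in(1,8/7]$, let $\varrho>0$ be small, and let $(\ell_n)_{n\ge0}$ satisfy $\ell_0\le1$ and $0<\ell_{n+1}\le\varrho\ell_n$. Define
\begin{equation}\label{Thetan}
\Theta_n(x)=b^n\ell_n^\sigma\,\Theta(x/\ell_n).
\end{equation}
In this section, implicit constants depend only on the objects fixed in Section \ref{S:prelim}. In particular they do not depend on $\beta$, $\varrho$, $(\ell_n)$, or the number of annuli.

\subsection{The approximating system}
Fix $N$, and let $J$ be the mollifier of radius $\varrho\ell_N$. Fix a real $F^0\in\cD$ with $(F^0,\chi_*)\ne0$. For $0<\epsilon\le1$, solve
\begin{equation}\label{approx}
\begin{gathered}
\partial_t\theta_n+V[J\theta]\cdot\nabla\theta_n=0\quad(0\le n\le N),\qquad\theta=\sum_{n=0}^N\theta_n,\\
\theta_n(0)=\Theta_n\quad(n<N),\qquad\theta_N(0)=\Theta_N+\epsilon\, b^N\ell_N^\sigma F^0(\cdot/\ell_N).
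\end{gathered}
\end{equation}
Every derivative of $V[J\theta]$ is bounded in terms of the conserved norm $\norm\theta_1$. So the solution is global, smooth, symmetric, and compactly supported at each time, and each $\theta_n$ conserves its $L^p$ norms. Put $f_n=\theta_n-\Theta_n$. Sums over annuli in this section are restricted to $0\le j\le N$.

By \emph{the units of annulus $n$} we mean that length is measured in units of $\ell_n$, time in units of $b^{-n}$, scalars in units of $b^n\ell_n^\sigma$, and velocity in units of $b^n\ell_n$. We denote the rescaled variables by $(X,\tau)$, and $d/d\tau$ by a dot. In these units, let $F_n$ be $f_n$, and let $G_n$ be $\sum_{j\ne n}f_j$. Then $[F_n]\lesssim1$, and $J$ has radius at most $\varrho$. Dropping the index $n$,
\begin{equation}\label{Feq}
\dot F+\big((\Omega+\tilde\Omega)X^\perp+W\big)\cdot\nabla F+W\cdot\nabla\Theta=0,\qquad W=V[JF]+V[JG].
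\end{equation}
Here $(\Omega+\tilde\Omega)X^\perp$ is the velocity $V[J\sum_j\Theta_j]$ in the same units.

Let $P=5+\sigma$. We follow the quantities
\begin{gather*}
a_n=(F_n,\chi_*),\qquad M_n=(F_n,z^3),\qquad Y_n=\norm{\jX^{9/2}F_n}_2,\\
h_n=\sum_{j>n}b^{j-n}\Big(\frac{\ell_j}{\ell_n}\Big)^{P}Y_j+\sum_{j<n}\Big(\frac{\ell_j}{\ell_n}\Big)^{P-1/4}Y_j .
\end{gather*}
These are the unstable amplitude, the third moment, the total size of the disturbance, and a bound for the influence of the other annuli. Note that $|a_n|\lesssim Y_n$.

\subsection{A priori estimates}
\begin{lemma}\label{L:inter}
In the units of annulus $n$, if $h=h_n\le1$, then
\begin{gather}
\norm{\jX^{-2}\tilde\Omega}_2\lesssim\varrho^{1/2},\qquad\norm{\jX^{-2}W}_2\lesssim\varrho+Y+h,\label{I1}\\
\norm{\jX^{-2}V_r[JG]\,1_{r\ge r_0}}_2\lesssim h,\qquad\norm{V_r[JG]\,1_{r\ge r_0}}_*\lesssim h^{2/9}.\label{I2}
\end{gather}
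Moreover, the velocity $W^{\rm out}$ generated by the $Jf_j$ with $j<n$ satisfies $\norm{W^{\rm out}}_*\lesssim h^{2/9}$.
\end{lemma}
\begin{proof}
Put $\rho_j=\ell_j/\ell_n$. In the units of annulus $n$, the function $f_j$ is $b^{j-n}\rho_j^\sigma F_j(X/\rho_j)$. Applying $J$ changes the norms used below by at most a constant factor.

An annulus $j>n$ contributes $O(b^{j-n}\langle X/\rho_j\rangle^{-2})$ to $\tilde\Omega$, and this has $L^2$ norm $O(b^{j-n}\rho_j)$. Since $\Omega(0)=0$, an annulus $j<n$ contributes $O((|X|/\rho_j)^{1/2})$. The mollification of the annuli $j\le n$ contributes $O(\varrho)$ in total. Summing gives the first bound in \eqref{I1}. The second follows from Lemma \ref{L:vel}(a), since $f_j$ has $L^2$ norm $b^{j-n}\rho_j^{1+\sigma}\norm{F_j}_2$.

The same formula shows that the annuli $j<n$ contribute $O(h)$ to the first norm in \eqref{I2}. By Lemma \ref{L:vel}(b) and scaling, annulus $j<n$ contributes to $\norm{W^{\rm out}}_*$ at most
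\[
C\rho_j^{1+2\sigma/9}Y_j^{2/9}=C\big(\rho_j^{P-1/2}Y_j\big)^{2/9}\le C\rho_j^{-1/18}h^{2/9}.
\]
These bounds sum to $O(h^{2/9})$.

It remains to treat $g=\sum_{j>n}Jf_j$. We have $[g]\lesssim\sum_{j>n}b^{j-n}\rho_j^{1/2}\lesssim1$. Since $\jX^{-3/2}\in L^2$, scaling gives
\begin{equation}\label{third}
\int|X|^3|g|\lesssim\sum_{j>n}b^{j-n}\rho_j^{P}Y_j,\qquad
\norm{\jX^2g\,1_{r>r_0/2}}_2\lesssim\sum_{j>n}b^{j-n}\rho_j^{P+1/2}Y_j .
\end{equation}
Both sums are at most $h$. Now apply Lemma \ref{L:vel}(c) to $g1_{r\le r_0/2}$, and Lemma \ref{L:vel}(a),(b) to $g1_{r>r_0/2}$.
\end{proof}

For a function $\phi\ge0$ of $\tau\ge0$, define
\[
\phi^\sharp(\tau)=\sup_{0\le s\le\tau}e^{\gamma(\tau-s)}\phi(s).
\]
Then $(\phi^\sharp)^\sharp=\phi^\sharp$ and $\int_0^\tau e^{\gamma_0(\tau-s)}\phi(s)\,ds\lesssim\phi^\sharp(\tau)$.

\begin{lemma}\label{L:ring}
There is $\delta_0>0$ such that the following holds when $\varrho$ is small. Work in the units of annulus $n$, with any origin of time. On an interval $[0,\tau_1]$ on which $Y,h\le\delta_0$,
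\begin{align}
\dot a&=\lambda a+(JG,\Xi)+O\big((\varrho^{1/2}+Y+h)Y\big),\qquad|(JG,\Xi)|\lesssim h,\label{R1}\\
Y&\lesssim e^{\gamma\tau}Y(0)+(|a|+h)^\sharp,\label{R2}\\
|M-\mu a|&\lesssim e^{\gamma\tau}Y(0)+\big(h+(\varrho^{1/2}+Y)Y\big)^\sharp.\label{R3}
\end{align}
\end{lemma}
\begin{proof}
Let $y=\norm F_2$ and $\mathsf e=h+(\varrho^{1/2}+Y)Y$.

\step{Test functions.} By \eqref{Feq} and \eqref{dual},
\[
\frac{d}{d\tau}(F,\chi)=(F,L\chi)+(JG,\Xi_\chi)+\big(F,(J-I)\Xi_\chi+\tilde\Omega\,\partial_\varphi\chi+W\cdot\nabla\chi\big).
\]
We have $\norm{(J-I)\Xi_\chi}_2\lesssim\varrho\norm{\nabla\Xi_\chi}_2\lesssim\varrho\norm\chi_\cX$. So, by \eqref{I1}, the last term is $O((\varrho^{1/2}+Y+h)Y\norm\chi_\cX)$. By \eqref{dual} and \eqref{I2}, the middle term is $O(h\norm\chi_\cX)$.

Taking $\chi=\chi_*$ gives \eqref{R1}. For $\chi\in\cD$, we test at time $s$ with $e^{(\tau-s)L}\chi^\flat$. Proposition \ref{P:annulus}(b) then gives
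\begin{equation}\label{flat}
|(F,\chi)-\mu_\chi a-\mu'_\chi\bar a|\le C_\chi\big(e^{\gamma\tau}Y(0)+\mathsf e^\sharp\big).
\end{equation}

\step{The $L^2$ norm.} By \eqref{Feq}, Lemma \ref{L:comm} with $\psi=\Theta$, and \eqref{I2},
\[
\tfrac12\tfrac{d}{d\tau}y^2\le|(\cK_0F,F)|+C\varrho y^2+Chy .
\]
The operator $\cK_0$ is compact, and $\cD$ is dense in the symmetric part of $L^2$. Hence there are finitely many fixed $\chi_i\in\cD$ with
\[
|(\cK_0F,F)|\le\tfrac12\gamma_0y^2+Cy\sum_i|(F,\chi_i)| .
\]
Gr\"onwall's lemma and \eqref{flat} give $y\lesssim e^{\gamma\tau}Y(0)+(|a|+\mathsf e)^\sharp$.

\step{The weighted norm.} Let $\cN=\int(r-2)_+^9F^2$, so that $Y^2\approx y^2+\cN$. In the region $r\ge2$ the function $F$ is simply transported, and only $W$ has a radial component. Hence
\[
\dot\cN\le9\,\cN^{8/9}\Big(\int_{r\ge2}|W_r|^9F^2\Big)^{1/9}\lesssim\cN^{8/9}\big(\norm{\jX^2F}_2+h\big)^{2/9}.
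\]
Here we used $[F]\lesssim1$, Lemma \ref{L:vel}(b), and \eqref{I2}. For any $\eta>0$ we have $\norm{\jX^2F}_2^2\le\eta\cN+C_\eta y^2$. So Young's inequality gives $\dot\cN\le\gamma_0\cN+C(y^2+h^2)$.

It follows that $Y^\sharp\lesssim e^{\gamma\tau}Y(0)+(|a|+h)^\sharp+(\varrho^{1/2}+\delta_0)Y^\sharp$. Absorbing the last term proves \eqref{R2}.

\step{The moment.} Apply \eqref{flat} to $\chi=\zeta z^3$, and use Proposition \ref{P:annulus}(c). The remaining part of $M$ is bounded by $\int(1-\zeta)r^3|F|$. The time derivative of this integral is at most
\[
C\norm{\jX^{-2}W_r1_{r\ge2}}_2\,\norm{\jX^4F}_2\lesssim(Y+h)Y\lesssim\mathsf e .
\]
This proves \eqref{R3}.
\end{proof}

\subsection{Transfer of the instability}
Let $c_0=|\mu\nu|/(2|\lambda|)$. We introduce two more constants $B_0$ and $\delta$, and put $B=B_0/\beta$. For fixed $0\le k\le N$, write
\[
\rho=\frac{\ell_{k+1}}{\ell_k},\qquad Z_j=\Big(\frac{\ell_j}{\ell_k}\Big)^PY_j,\qquad D=\sum_{j>k}b^{j-k}Z_j .
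\]
We say that $(H_k)$ holds at a given time if
\[
(H_k)\qquad D\le2\rho^P,\qquad Z_j\le\delta B^{k+1-j}\rho^P\quad(0\le j\le k),\qquad|a_k|\ge\frac{c_0\delta}{\beta}\rho^P .
\]
The first condition confines the annuli that are no longer under control. The last says that annulus $k$ has been excited more strongly than those annuli can undo.

\begin{prop}\label{P:transfer}
For every sufficiently large $B_0$, there are $\delta,\beta,\varrho>0$, independent of $N$ and $(\ell_n)$, with the following property. If $(H_k)$ holds at time $t'$, then there is a time
\[
t''\in\big(t',\,t'+Cb^{-k}\log(\ell_k/\ell_{k+1})\big]
\]
at which $|a_k|=\delta$ and $|(G_k,\chi_*)|\le\delta/2$, and at which $(H_{k-1})$ holds if $k\ge1$.
\end{prop}

\begin{proof}
Let $K$ be a large constant, and set
\[
C_1=\frac{B_0}{c_0},\qquad R=\frac{c_0\delta}{\beta},\qquad\epsilon_0=\frac KR+K^2C_1^2\delta .
\]
The parameters are chosen in the following order: $K$ and $B_0$ large, then $\delta$ small, then $\beta$ small, and finally $\varrho$ small. In particular $\epsilon_0$, $1/R$, and $C_1/B$ are as small as we please. Implicit constants depend on none of these parameters.

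We use the time $\tau=b^k(t-t')$, and write $E=|a_k|$. From $(H_k)$ and $|a_k|\lesssim Y_k$,
\begin{equation}\label{init}
R\rho^P\le E(0)\lesssim\delta B\rho^P,\qquad Z_j(0)\le C_1B^{k-j}E(0)\quad(j\le k).
\end{equation}
Define
\[
\varpi(\tau)=KR^{-1}e^{-\kappa\tau/4}+\varrho^{1/8},\qquad\bar E(\tau)=E(\tau)\big(1+Be^{-\beta\kappa\tau/4}\big).
\]
Consider the largest interval $[0,\tau_*]$ on which $E\le\delta$ and
\begin{equation}\label{boot}
Y_k\le KC_1E,\qquad D\le\varpi E,\qquad Z_j\le\tfrac12B^{k-j}\bar E\quad(j<k).
\end{equation}
All of these inequalities are strict at $\tau=0$. We will show that the three in \eqref{boot} remain strict.

By the definition of $h_n$,
\begin{equation}\label{Hj}
\mathsf H_n:=\Big(\frac{\ell_n}{\ell_k}\Big)^Ph_n=\sum_{j>n}b^{j-n}Z_j+\sum_{j<n}\Big(\frac{\ell_n}{\ell_j}\Big)^{1/4}Z_j .
\end{equation}
Since $\bar E\le2BE$ and $\varrho$ is chosen last, \eqref{boot} implies
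\begin{equation}\label{small}
h_k\le2\varpi E,\qquad Y_j+h_j\le\varrho^{1/2}\quad(j<k).
\end{equation}
So Lemma \ref{L:ring} applies to every annulus $j\le k$.

\step{Growth of annulus $k$.} By \eqref{R1}, \eqref{boot}, and \eqref{small},
\[
|\dot a_k/a_k-\lambda|\lesssim\varpi+K^2C_1^2E\le\epsilon_0+\varrho^{1/8}.
\]
Thus $E$ grows at a rate between $\kappa/2$ and $2\kappa$, and $\int_0^\tau E\lesssim\delta$. Integrating the first inequality above, we obtain for $0\le s\le\tau$ that
\begin{equation}\label{growth}
a_k(s)=a_k(\tau)\exp\Big(-\lambda(\tau-s)+O\big(\epsilon_0+\varrho^{1/8}(\tau-s)\big)\Big).
\end{equation}
In particular,
\begin{equation}\label{env}
E(s)\le2E(\tau)e^{-\kappa(1-\beta/8)(\tau-s)},\qquad\bar E(s)\le2\bar E(\tau)e^{-\kappa(1-3\beta/8)(\tau-s)}.
\end{equation}
So $E^\sharp\lesssim E$ and $\bar E^\sharp\lesssim\bar E$. With $c=(\kappa-\gamma)/2$, we also have $e^{\gamma\tau}E(0)\lesssim e^{-c\tau}E(\tau)$.

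Now \eqref{R2} and \eqref{init} give
\begin{equation}\label{Yk}
Y_k\lesssim(1+C_1e^{-c\tau})E\le\bar E .
\end{equation}
For large $K$, this improves the first bound in \eqref{boot}.

\step{The inner annuli remain confined.} Work in the units of annulus $k$. For $j>k$, let $\rho_j=\ell_j/\ell_k$ and $m_j=\int|X|^9\theta_j^2$. The conserved quantities $\norm{\theta_j}_\infty$ (if $\sigma=1$) and $\norm{\theta_j}_2$ (if $\sigma=0$) are $O(b^{j-k}\rho_j)$. Therefore
\[
\frac{d}{d\tau}m_j^{1/9}\le\Big(\int|W|^9\theta_j^2\Big)^{1/9}\lesssim(b^{j-k}\rho_j)^{2/9}\norm W_* .
\]
By scaling, $b^{j-k}(Z_j+\rho_j^P)\approx\rho_j^{-1/2}m_j^{1/2}+b^{j-k}\rho_j^P$. Summing over $j>k$ and using $D(0)\le2\rho^P$, we find
\[
D(\tau)\lesssim\rho^P+\rho^{1/2}\Big(\int_0^\tau\norm W_*\,ds\Big)^{9/2}.
\]

By Lemma \ref{L:vel}(b) and scaling, the annuli $j>k$ contribute $O(\rho^{1+2\sigma/9})$ to $\norm W_*$. By Lemmas \ref{L:vel}(b) and \ref{L:inter}, the annuli $j\le k$ contribute $O((KC_1E)^{2/9})$. Since $E$ grows exponentially, and $\rho^P\le E(0)/R$,
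\[
D\lesssim\rho^P(1+\tau)^{9/2}+\rho^{1/2}KC_1E\lesssim\big(R^{-1}e^{-\kappa\tau/4}+\varrho^{1/2}KC_1\big)E .
\]
This improves the second bound in \eqref{boot}.

\step{The outer annuli remain small.} Let $j<k$ and $A_j=(\ell_j/\ell_k)^Pa_j$. By \eqref{Hj}, \eqref{boot}, and \eqref{Yk},
\[
\mathsf H_j+\varrho^{1/2}Z_j\lesssim B^{k-j-1}\bar E .
\]
The time variable of annulus $j$ is $b^{j-k}\tau$. So \eqref{R1} and \eqref{small} give
\[
\dot A_j=b^{j-k}\lambda A_j+O(B^{k-j-1}\bar E).
\]
We have $b^{j-k}\kappa\le\kappa/b\le\kappa(1-7\beta/8)$. Hence, by \eqref{init} and \eqref{env},
\[
|A_j|\lesssim C_1B^{k-j}Ee^{-\beta\kappa\tau/2}+\beta^{-1}B^{k-j-1}\bar E\lesssim\Big(\frac{C_1}{B}+\frac1{B_0}\Big)B^{k-j}\bar E .
\]
Next apply \eqref{R2} to annulus $j$. Its slower time variable only decreases $e^{\gamma\tau}$ and the operation $\sharp$. We obtain
\[
Z_j\lesssim\Big(\frac{C_1}{B}+\frac1{B_0}\Big)B^{k-j}\bar E .
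\]
This improves the third bound in \eqref{boot}.

\step{The end of the interval.} It follows that $E(\tau_*)=\delta$. By \eqref{init} and the bounds on the growth rate of $E$, we have $\tau_*\lesssim\log(1/\rho)$. Also $\tau_*\to\infty$ as $\varrho\to0$, uniformly in $k$, $N$, and $(\ell_n)$. Let $t''=t'+b^{-k}\tau_*$.

At this time $\bar E\le2\delta$. Hence
\[
Z_j\le\delta B^{k-j}\quad(j<k),\qquad b(Y_k+D)\le2 .
\]
After a change of units, these are the first two conditions of $(H_{k-1})$.

We have $|\chi_*|\lesssim r^3$ and $\chi_*\in L^2$. We use the first fact, as in \eqref{third}, for the inner annuli, and the second for the outer ones. This gives $|(G_k,\chi_*)|\lesssim h_k\le2\varpi\delta$, so $|(G_k,\chi_*)|\le\delta/2$.

\step{Resonance.} Let $k\ge1$ and $A=A_{k-1}$. It remains to prove that $|A(\tau_*)|\ge c_0\delta/\beta$.

We compute the forcing term $(JG_{k-1},\Xi)$ in \eqref{R1}, multiplied by $(\ell_{k-1}/\ell_k)^P$. Put $\rho'=\ell_k/\ell_{k-1}$. By Proposition \ref{P:annulus}(d), annulus $k$ contributes
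\[
b(\rho')^{-3}\int JF_k(X)\,\Xi(\rho'X)\,dX=b\nu M_k+O(\varrho^{1/4}Y_k).
\]
Here we used that $Jz^3=z^3$, because $z^3$ is harmonic, and that $\jX^{13/4-9/2}\in L^2$.

Since $|\Xi|\lesssim r^3$, the annuli $j>k$ contribute $O(D)$. Since $\Xi\in L^2$, the annuli $j<k-1$ contribute $O(\varrho^{1/4}B^2\bar E)$. We replace $M_k$ by $\mu a_k$ using \eqref{R3}. With \eqref{boot} and \eqref{small}, the result is
\[
\dot A=\frac\lambda bA+\mu\nu\,a_k+O\big((\epsilon_0+\varrho^{1/8}+C_1e^{-c\tau})E\big).
\]

Solve this equation by Duhamel's formula, and insert \eqref{growth} with $\tau=\tau_*$. The term coming from $A(0)$ is $O(C_1B\delta e^{-\beta\kappa\tau_*/2})$, by \eqref{init} and \eqref{env}. With $v=\tau_*-s$, the integral term is
\begin{multline*}
\mu\nu\,a_k(\tau_*)\int_0^{\tau_*}e^{-\lambda\beta v/b}\,dv\\
+O\Big(\delta\int_0^{\tau_*}e^{-\beta\kappa v/2}\big(\epsilon_0+\varrho^{1/8}(1+v)+C_1e^{-c(\tau_*-v)}\big)\,dv\Big).
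\end{multline*}
Therefore
\[
A(\tau_*)=\frac{b\mu\nu}{\lambda\beta}\,a_k(\tau_*)+O\Big(\frac{\epsilon_0\delta}{\beta}\Big)+o(1)\qquad\text{as }\varrho\to0 ,
\]
where the $o(1)$ is uniform in $k$, $N$, and $(\ell_n)$. The first term has modulus $2bc_0\delta/\beta$. Since $\epsilon_0$ is small and $\varrho$ is chosen last, we conclude that $|A(\tau_*)|\ge c_0\delta/\beta$.
\end{proof}

\section{Nonuniqueness without Osgood's condition}\label{S:nonuniq}

\begin{theorem}\label{T:nonuniq}
Suppose that $\int_2^\infty dp/\Gamma(p)<\infty$. There is a radial, compactly supported $\theta^0$, smooth away from the origin and nonpositive if $\sigma=0$, such that
\begin{equation}\label{databound}
\sigma\norm{\nabla\theta^0}_p+\norm{\nabla V[\theta^0]}_p\le\Gamma(p)\qquad(p\ge2),
\end{equation}
and such that \eqref{eq} has a continuum of global admissible solutions with datum $\theta^0$. Each of them fails to be radial at a sequence of times tending to zero.
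\end{theorem}

\begin{proof}
Fix $B_0$ as in Proposition \ref{P:transfer}, so large that also
\begin{equation}\label{seed}
c_0\norm{\jX^{9/2}F^0}_2\le B_0|(F^0,\chi_*)| .
\end{equation}
Then fix $\delta$, $\beta$, and $\varrho$ as in that proposition. From now on, constants may depend on these parameters.

\step{Choice of scales.} Since $\Gamma$ is unbounded, the numbers $p_n=\inf\{p\ge2:\Gamma(p)\ge b^n\}$ are finite. If $2\le p<p_n$, then $b^n>\Gamma(p)$. Therefore
\[
\sum_{n\ge0}b^{-n}(p_n-2)\le\int_2^\infty\sum_{n:\,b^n>\Gamma(p)}b^{-n}\,dp\le\frac b\beta\int_2^\infty\frac{dp}{\Gamma(p)}<\infty .
\]
Define
\[
s_n=\sum_{j=0}^nb^{(n-j)/2}\big(p_j+\log(1/\varrho)\big),\qquad\ell_n=e^{-s_n}.
\]
Then $s_n>p_n$ and $s_{n+1}\ge\sqrt b\,s_n+\log(1/\varrho)$. In particular $\ell_{n+1}\le\varrho\ell_n$. Exchanging the order of summation gives
\begin{equation}\label{summable}
\sum_{n\ge0}b^{-n}s_n\lesssim\sum_{j\ge0}b^{-j}\big(p_j+\log(1/\varrho)\big)<\infty .
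\end{equation}

\step{The initial datum.} Let $\theta^0=\sum_{n\ge0}\Theta_n$, with $\Theta_n$ as in \eqref{Thetan}. The sum is locally finite away from the origin. The functions $\nabla\Theta$ and $\nabla V[\Theta]$ lie in $L^2\cap L^\infty$. So, by scaling, the left side of \eqref{databound} is at most $C\sum_nb^ne^{-2s_n/p}$.

Let $j$ be the first index with $s_j>p$. If $j\ge1$, then $p\ge s_{j-1}>p_{j-1}$. Thus $b^j\le b\Gamma(p)$, and this also holds if $j=0$. Since $s_n\ge b^{(n-j)/2}p$ for $n\ge j$,
\[
\sum_nb^ne^{-2s_n/p}\le\sum_{n<j}b^n+\sum_{n\ge j}b^n\exp\big(-2b^{(n-j)/2}\big)\lesssim b^j\lesssim\Gamma(p).
\]
So \eqref{databound} holds up to a constant factor. That factor is removed at the end of the proof by the invariance $\theta\mapsto c\,\theta(ct,\cdot)$, with $c>0$ small.

\step{Approximating sequence.} For each $N$, let $\theta^N$ be the solution $\theta$ of \eqref{approx}, with $\epsilon$ determined by
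\[
\epsilon\,|(F^0,\chi_*)|=\frac{c_0\delta}{\beta}\Big(\frac{\ell_{N+1}}{\ell_N}\Big)^P .
\]
We have $\epsilon\le1$, since $\varrho$ is small. By \eqref{seed}, $(H_N)$ holds at $t=0$.

Apply Proposition \ref{P:transfer} successively for $k=N,N-1,\dots,0$. We obtain times
\[
0<t_k^N\le T_k:=C\sum_{j\ge k}b^{-j}s_{j+1}
\]
at which $|(F_k+G_k,\chi_*)|\ge\delta/2$. By \eqref{summable}, each $T_k$ is finite and $T_k\to0$. Radial functions have zero pairing with $\chi_*$, so in the original variables
\begin{equation}\label{observe}
\big|\big(\theta^N(t_k^N),\chi_*(\cdot/\ell_k)\big)\big|\ge\tfrac12\delta\,b^k\ell_k^{2+\sigma}\qquad(0\le k\le N).
\end{equation}

\step{The limit is an admissible solution.} Since $s_n$ grows at least geometrically, $\theta^N(0)\to\theta^0$ in $L^p$ for every $p<\infty$. The norms $\norm{\theta^N(t)}_p$ are constant in time. By Lemma \ref{L:vel}(a), the functions $t\mapsto(\theta^N(t),\psi)$ are uniformly Lipschitz for each $\psi\in C_c^\infty$. Hence, along a subsequence, $\theta^N(t)\rightharpoonup\theta(t)$ in $L^2$, locally uniformly in $t\ge0$.

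The radius of the mollifier tends to zero. So Lemma \ref{L:comm} gives
\[
\int\theta^N\,V[J\theta^N]\cdot\nabla\psi\longrightarrow\int\theta\,V[\theta]\cdot\nabla\psi
\]
for each $t$, with a uniform bound. Thus $\theta$ solves \eqref{eq} with datum $\theta^0$.

The inequalities $\norm{\theta(t)}_p\le\norm{\theta^0}_p$ follow by weak lower semicontinuity, and for $p=\infty$ by letting $p\to\infty$. If $\sigma=0$, the velocities are uniformly bounded by Lemma \ref{L:vel}(b), so the supports stay bounded on bounded time intervals. Hence $\theta$ is admissible.

\step{The limit is not steady.} By a diagonal argument, we may assume that $t_k^N\to t_k\in[0,T_k]$ for every $k$. Since $\chi_*\in L^2$, the bound \eqref{observe} holds for $\theta(t_k)$. So $\theta(t_k)$ is not radial, and in particular $t_k>0$.

Finally, rotate $\theta$ through an angle $\alpha\in[0,2\pi/3)$. This gives an admissible solution with the same datum. It multiplies the nonzero pairing in \eqref{observe} by $e^{3i\alpha}$, so these solutions are distinct.
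\end{proof}

\begin{corollary}\label{C:3D}
Suppose that \eqref{osgood} fails. There is a bounded steady solution $u^0$ of the Euler equations on $\R^3$ with
\[
\sup_{x\in\R^3}\norm{\nabla u^0}_{L^p(B_1(x))}\le2\Gamma(p)\qquad(p\ge2)
\]
which is also the initial velocity of a continuum of unsteady weak solutions. These have bounded pressure and lie in $L^\infty(0,\infty;C^r(\R^3))$ for every $r<1$.
\end{corollary}
\begin{proof}
Take the solutions of Theorem \ref{T:nonuniq} with $\sigma=0$. Their vorticities are bounded in every $L^p(\R^2)$ with $p<\infty$, uniformly in time. So $u=V[\theta]$ is bounded in $L^4\cap C^r$ for every $r<1$. The pressure $(-\Delta)^{-1}\partial_i\partial_j(u_iu_j)$ is then bounded. Extend $u$ to $\R^3$ with third component zero and no dependence on $x_3$.
\end{proof}

\appendix
\section{Construction of the unstable annulus}\label{A:annulus}

\begin{proof}[Proof of Proposition \ref{P:annulus}]
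For $n\ge1$,
\[
\cG(g(r)e^{in\varphi})=e^{in\varphi}\int_0^\infty k_n(r,r')g(r')\,r'dr',
\]
where $k_n$ is symmetric in $(r,r')$. For $t=r/r'<1$, the kernel is $k_n=t^n/(2n)$ if $\sigma=0$. If $\sigma=1$, the classical formula for the Laplace coefficients gives
\[
k_n=\frac{2t^n}{\pi r'}I_n(t),\qquad I_n(t)=\int_0^1\frac{\xi^{2n}\,d\xi}{\sqrt{(1-\xi^2)(1-t^2\xi^2)}} .
\]
In both cases $0<k_n\le t^{n-3}k_3$ for $n\ge3$.

Since $V[\Theta]=\cG\nabla^\perp\Theta$, we have
\[
\Omega(r)=\frac1r\int k_1(r,r')\Theta'(r')\,r'dr',\qquad\Omega(0)=\frac12\int\Theta'(r)\,r^{-\sigma}dr .
\]
On angular mode $n$, the operator $L$ acts by $L(ge^{in\varphi})=in(\mathcal A_ng)e^{in\varphi}$, where
\[
\mathcal A_ng=\Omega g-\int k_n(\cdot,r')g(r')\Theta'(r')\,dr' .
\]

\step{Choice of the profile.} By dominated convergence, $k_1(r,r')r'/r-k_3(r,r')$ extends continuously to the diagonal. Its value there is $d\,r^{-\sigma}$, where
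\[
d=\frac13\quad(\sigma=0),\qquad d=\frac2\pi\int_0^1(\xi^2+\xi^4)\,d\xi=\frac{16}{15\pi}\quad(\sigma=1).
\]
Choose $r_1>0$ with $r_1^3<1/2$ and
\begin{equation}\label{tune}
(1+r_1^{2+\sigma})\,k_1(r_1,1)=2d\,r_1 .
\end{equation}
If $\sigma=0$, the solution is $r_1^2=1/3$. If $\sigma=1$, the equation reads $(1+r_1^3)I_1(r_1)=16/15$. Its left side is $\pi/4<16/15$ at $r_1=0$, and is at least $3\pi/8>16/15$ at $r_1^3=1/2$. So a suitable root exists.

Let $\eta\in C_c^\infty(-1,1)$ be nonnegative with integral one. For small $w>0$, define $\Theta\in C_c^\infty$ by
\[
\Theta'(r)=\frac1w\,\eta\Big(\frac{r-1}{w}\Big)-\frac qw\,\eta\Big(\frac{r-r_1}{w}\Big),
\]
with $q>0$ chosen so that $\Omega(0)=0$. Then $q\to r_1^\sigma$ as $w\to0$. If $\sigma=0$, then $q=1$ and $\Theta\le0$. This gives (a), with $r_0=r_1/2$.

\step{Spectrum on the two layers.} Consider $\mathcal A_n$ on $H=L^2(|\Theta'|dr)=H_1\oplus H_2$, where $H_1$ corresponds to the layer near $r_1$ and $H_2$ to the layer near $1$. Since $\Theta'$ has one sign on each layer,
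\[
\mathcal A_n=\begin{pmatrix}S_{n,1}&-Q_n\\Q_n^*&S_{n,2}\end{pmatrix},
\]
where the $S_{n,i}$ are bounded and self-adjoint, and $Q_n$ has kernel $k_n$. The off-diagonal part is skew-adjoint. So the spectrum of $in\mathcal A_n$ has real part at most $n\norm{Q_n}$.

Let $\kappa_0=r_1^{\sigma/2}k_3(r_1,1)$. For $n=3j\ge6$, uniformly in $j$ as $w\to0$,
\begin{equation}\label{higher}
n\norm{Q_n}\le j\big(r_1^3+o(1)\big)^{j-1}\big(3\kappa_0+o(1)\big)\le2r_1^3\cdot3\kappa_0+o(1).
\end{equation}
The right side is less than $3\kappa_0$ by a fixed amount, because $r_1^3<1/2$.

Now take $n=3$, and let $e_i$ be the positive constant unit vector in $H_i$. By the formula for $\Omega$ and the continuity noted above, $S_{3,i}e_i=c_ie_i+o(1)$, where
\[
c_1=-d+\frac{k_1(r_1,1)}{r_1},\qquad c_2=d-r_1^{1+\sigma}k_1(r_1,1).
\]
By \eqref{tune}, $c_1=c_2$. Also $Q_3$ is within $o(1)$, in norm, of the rank-one operator $g\mapsto\kappa_0\langle g,e_2\rangle_He_1$.

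Hence $\mathcal A_3$ is within $o(1)$, in norm, of the orthogonal sum of
\[
\begin{pmatrix}c_1&-\kappa_0\\\kappa_0&c_1\end{pmatrix}\quad\text{on }\operatorname{span}(e_1,e_2)
\]
and a self-adjoint operator on the complement. This sum is normal, and its only non-real eigenvalues are the simple eigenvalues $c_1\pm i\kappa_0$. Therefore $3i\mathcal A_3$ has an algebraically simple eigenvalue $\lambda=3\kappa_0+3ic_1+o(1)$, with eigenvector $g_*=e_1+ie_2+o(1)$. The rest of its spectrum has real part at most $o(1)$. For each fixed exponent $l$,
\begin{equation}\label{moments}
\int r^lg_*\Theta'\,dr=-r_1^{l+\sigma/2}+i+o(1).
\end{equation}

Fix $w$ so small that \eqref{moments} is nonzero for $l=3$ and $l=-3-\sigma$. By \eqref{higher}, we may also arrange that, for some $\gamma_0\in(0,\re\lambda)$, all spectrum other than $\lambda$ of the operators $in\mathcal A_n$, $n=3,6,9,\dots$, has real part less than $\gamma_0$.

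\step{Test functions on the plane.} For $n\in\{3,6,9,\dots\}$, let $\cX_n$ be the Banach space of $C^1$ functions of angular mode $n$ with finite $\cX$ norm. On $\cX_n$, the operator $L$ is the sum of multiplication by $in\Omega$ and the map $\chi\mapsto\Xi_\chi$. The first is bounded, with purely imaginary spectrum. The second is compact, since $\Xi_\chi$ is bounded in $C^{1,1/2}$ and decays like $r^{-3}$, together with its gradient. By the analytic Fredholm theorem, the spectrum of $L$ off the imaginary axis consists of isolated eigenvalues of finite multiplicity.

Restriction to the two layers intertwines $L$ with $in\mathcal A_n$. It is injective on each of the corresponding generalized eigenspaces, because $L$ acts as multiplication by $in\Omega$ on functions that vanish on the layers. Conversely, $g_*$ extends to an eigenfunction $\chi_*\in\cX_3$ by the formula $\chi_*=(\lambda-3i\Omega)^{-1}\Xi_{\chi_*}$, whose right side depends only on the values on the layers. Iterating this formula shows that $\chi_*$ is smooth.

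So $\lambda$ is a simple eigenvalue of $L$ on $\cX_3$. All other spectrum on the spaces $\cX_n$ has real part less than $\gamma_0$. For a bounded operator, the growth bound of the exponential equals the spectral bound. Negative modes follow by complex conjugation, and $L=0$ on radial functions. This proves (b).

The operator $\mathcal A_3$ is symmetric for the bilinear form $\int g\tilde g\,\Theta'dr$. Since $\lambda$ is simple, $\mu_\chi$ is therefore a nonzero multiple of $\int gg_*\Theta'dr$ when $\chi=ge^{3i\varphi}$. Now (c) follows from \eqref{moments} with $l=3$.

Finally,
\[
\Xi=-3ie^{3i\varphi}\int k_3(r,r')g_*(r')\Theta'(r')\,dr' .
\]
This function is bounded and decays like $r^{-3}$. As $r\to0$, we have $k_3(r,r')=Cr^3(r')^{-3-\sigma}+O(r^5)$ with $C>0$. So (d) follows from \eqref{moments} with $l=-3-\sigma$.
\end{proof}

\end{document}
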